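\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\dd}{\mathfrak{d}}

\begin{document}

\title[Phase coexistence for a reaction-diffusion model]
{Phase coexistence for a reaction-diffusion model in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
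  We study the Glauber+Kawasaki process on $\Z^d$, $d\ge3$, with strictly
  positive flip rates, stirring rate of order $N^2$, and a potential with
  two wells of equal depth. For generic reflection-invariant rates and all
  large $N$, the process has two invariant measures whenever the external
  field lies in an interval of length of order $N^{-2}$. The end points of
  the interval are given by the extreme eigenvalues of an explicit matrix.
  Outside the interval only one phase is present.
\end{abstract}

\maketitle

\section{Introduction}

One of the first questions in a thermodynamic theory of nonequilibrium
stationary states is whether a given dynamics has more than one phase. It is
also a hard one. The stationary states of a non-reversible dynamics are
seldom explicit, and the tools which establish phase transitions in
equilibrium do not apply to them.

This article addresses the question for the model of De Masi, Ferrari and
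Lebowitz \cite{dfl}. Spins on $\Z^d$ flip at strictly positive rates and
are exchanged between neighboring sites at rate $N^2/2$. On the spatial scale
$N$, as $N\to\infty$, the density follows the equation
\begin{equation}\label{rd}
\partial_t\rho \;=\; (1/2)\De\rho+F(\rho)\;,\qquad F=B-D\;,
\end{equation}
where $B$ and $D$ are the birth and death rates. When $F$ derives from a
double-well potential, \eqref{rd} has two stable constant solutions
$\rho_-<\rho_+$. The problem is to decide whether they correspond to two
phases of the particle system at a large but fixed $N$.

Much is known about the stationary state on a one-dimensional torus with $N$
sites. Landim and Tsunoda \cite{lt} proved that it concentrates on the
stationary solutions of \eqref{rd}, together with a dynamical large deviation
principle. Farf\'an, Landim and Tsunoda \cite{flt} derived its large
deviations, and Cardoso, Landim and Tsunoda \cite{clt} its critical
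fluctuations. On a torus, however, the stationary state is unique, and the two
wells can only produce metastability. In infinite volume, Durrett and Neuhauser
\cite{dn} showed, for models with an absorbing state, that the long time
behavior is governed by the sign of the speed of the traveling wave of
\eqref{rd}. For positive rates, Brassesco, Presutti, Sidoravicius and Vares
\cite{bpsv} proved ergodicity for a model whose wells have different depths,
and Hinojosa \cite{hin} showed that the deeper well is selected.

When the wells have the same depth the wave stands still, and \eqref{rd} gives
no answer. It predicts that a droplet of radius $R$ shrinks at speed $1/R$, but
at fixed $N$ any error term dominates this effect for large $R$. To our
knowledge, no strictly positive rate was known for which the process fails to be
ergodic at large $N$.

We prove that in dimensions $d\ge3$ such a failure is the rule, and we determine
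where it occurs. Assume that the wells have equal depth, and add a field
$hN^{-2}$. We attach to the flip rates an explicit symmetric matrix $Q$, with
extreme eigenvalues $\la_{\min}\le\la_{\max}$. Theorem \ref{main} gives the
following phase diagram for large $N$:
\[
\begin{array}{ll}
h<-\la_{\max}: & \text{every invariant measure is close to the phase }\rho_-\,;\\
-\la_{\max}<h<-\la_{\min}: & \text{the phases $\rho_-$ and $\rho_+$ coexist}\,;\\
h>-\la_{\min}: & \text{every invariant measure is close to the phase }\rho_+\,.
\end{array}
\]
The dynamics is not assumed to be attractive. Theorem \ref{generic} asserts that,
for any prescribed $B$ and $D$, the middle interval is nonempty for an open dense
set of the rates invariant under $x\mapsto-x$. It also exhibits arbitrarily small
nearest-neighbor perturbations of the Ising-type rates of \cite{dfl} which leave
\eqref{rd} unchanged and are not ergodic for any large $N$, with no field at all.

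Thus the equal-depth rule predicts the position of the transition but not its
nature. Coexistence takes place on an open set of rates, whereas in the Ising
model it requires a vanishing field. The result does not cover $d\le2$, and it
leaves open the existence of a transition for fully symmetric rates, including the
unperturbed ones of \cite{dfl}; see Remark \ref{limits}.

The mechanism is a front speed whose sign depends on the direction. It is
responsible for the non-ergodicity of Toom's automaton \cite{toom} and of its
continuous time versions \cite{gray}, and Bennett and Grinstein \cite{bg} explained
why it produces coexistence on open sets of parameters. Liu, Guo and Evans
\cite{lge,gle} observed it in simulations of the quadratic contact process, with
and without hopping. Automata which squeeze the two phases along different axes
appear in Lake and Ro \cite{lr}. The difficulty here is that fast stirring makes
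the macroscopic equation isotropic. The mechanism survives only in a correction
of order $N^{-2}$ to \eqref{rd}, to which the microscopic correlations contribute
and which, for $d=3$, is smaller than the fluctuations of the density.

\medskip
\noindent{\bf Comments on the proof}. We do not work with block averages. The
macroscopic variable is the conditional expectation of the configuration one or
two time units ahead. Between integer times it solves \eqref{rd} with an explicit
correction of order $N^{-2}$, up to an error $o(N^{-2})$ which is uniform over all
configurations. This is proved with the correlation functions of De Masi and
Presutti \cite{dp}, and it requires no information on the invariant measures. At
integer times the variable has martingale jumps, of size smaller than $N^{-7/6}$.

The jumps are too large to be treated as errors. We add to the standing wave their
linear response, and obtain a random supersolution in the spirit of Fife and McLeod
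\cite{fm}. The response spreads along the front, and for $d\ge3$ it stays small. After
a time $N^{7/8}$ the drift dominates, and a front with normal $n$ is seen to move at a
speed proportional to $N^{-2}(h+n\cdot Qn)$.

If this speed is negative in one direction, droplets of the phase $\rho_+$ are squeezed
between two parallel planes, and Toom's theorem shows that the phase $\rho_-$ is
stable. If it is negative in all directions, large droplets of the phase $\rho_-$
grow and invade the space.

Section 2 contains the model and the statements. Fluctuations are estimated in
Section 3, and the correction to \eqref{rd} is derived in Section 4. Section 5 is
devoted to fronts. The two theorems are proved in Sections 6 and 7, and Section 8
collects the properties of the standing wave.

\section{Notation and Results}

We fix $d\ge3$, and $N$ is always large enough. Constants $C$ may change from line to
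line. They may depend on $d$, on the rate $c$, on a bound for the perturbation
$\hat c$ and on fixed auxiliary parameters, but not on $N$, on the initial
configuration or on the site. The symbols $O(\cdot)$ and $o(\cdot)$ are uniform in the
same sense. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable and
$|\cdot|_p$ for the $\ell^p$ norm of a function on $\Z^d$.

\subsection{Reaction-diffusion model}

Let $\Omega=\{0,1\}^{\Z^d}$, $(\tau_x\eta)(y)=\eta(x+y)$ and
$\Lambda=\{-M,\dots,M\}^d$, $M\ge1$. Let $c>0$ and $\hat c$ be real functions of the
coordinates in $\Lambda$. Denote by $\eta^{x,y}$ the configuration $\eta$ with the
spins at $x$ and $y$ exchanged, and by $\eta^x$ the one with the spin at $x$ flipped.
Set
\[
\LL_Kg(\eta)=\sum_{x}\sum_{i=1}^d[g(\eta^{x,x+e_i})-g(\eta)]\;,\qquad
\LL_Gg(\eta)=\sum_xc(\tau_x\eta)[g(\eta^x)-g(\eta)]\;,
\]
and define $\hat\LL_G$ as $\LL_G$ with $\hat c$ in place of $c$. We study the Feller
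process $\eta_t$ generated by
\[
\LL_N\;=\;\frac{N^2}{2}\,\LL_K+\LL_G+\frac1{N^2}\,\hat\LL_G\;.
\]
Its flip rate $c_N=c+N^{-2}\hat c$ is strictly positive. Expectation for the process
started from $\eta$ is denoted by $\E_\eta$, and $\mathbf 0$, $\mathbf 1$ are the
constant configurations.

Let $\nu_r$ be the Bernoulli product measure of density $r$, and put
$f=(1-2\eta(0))c$, $\hat f=(1-2\eta(0))\hat c$, $f_N=f+N^{-2}\hat f$. Then
\[
B(r)=\nu_r\big((1-\eta(0))c\big)\;,\quad D(r)=\nu_r\big(\eta(0)c\big)\;,\quad
F(r)=\nu_r(f)\;,\quad \hat F(r)=\nu_r(\hat f)\;.
\]
We make two assumptions on $c$, and none on $\hat c$.
\begin{itemize}
\item[(H1)] $c$ is invariant under the reflection $x\mapsto-x$ of $\Z^d$.
\item[(H2)] $F$ has exactly three zeros $\rho_-<\rho_0<\rho_+$ in $[0,1]$,
$F'(\rho_\pm)<0$, and $\int_{\rho_-}^{\rho_+}F(r)\,dr=0$.
\end{itemize}
As $F(0)>0>F(1)$, the zeros lie in $(0,1)$. The function
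$\Phi(r)=-4\int_{\rho_-}^rF$ is positive on $(\rho_-,\rho_+)$. The \emph{field} is
\[
h\;=\;\frac1{\rho_+-\rho_-}\int_{\rho_-}^{\rho_+}\hat F(r)\,dr\;.
\]
For example, $\hat c=h(1-2\eta(0))$ has field $h$.

\subsection{The matrix $Q$}

Extend $f$ to real configurations as a function which is affine in each coordinate.
For $A\subset\Lambda$, let $\partial_Af$ be its derivative in the coordinates in $A$,
and $f_A(r)$ the value of $\partial_Af$ at the constant configuration $r$. We write
$f_y$ and $f_{yz}$ when $A=\{y\}$ and $A=\{y,z\}$.

For finite sets $A,A'$ with $|A|=|A'|\ge2$, let $G(A,A')$ be the mean total time spent
at $A'$ by the exclusion process generated by $\LL_K/2$ and started from $A$. Define
\begin{gather*}
s_A(r)=\nu_r\Big(\LL_G\prod_{x\in A}(\eta(x)-r)\Big)\;,\qquad
g_i(y-z)=\sum_xG(\{y,z\},\{x,x+e_i\})\;,\\
\kappa(r)=\sum_{A\subset\Lambda,\,|A|\ge2}f_A(r)\sum_{A'}G(A,A')\,s_{A'}(r)\;.
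\end{gather*}
The function $s_A$ vanishes unless $A\subset x+\Lambda$ for some $x\in A$. Hence, by
\eqref{close} below, the series converge, and $\kappa$ is a polynomial. Let $Q$ be the
symmetric matrix such that, for unit vectors $n$,
\begin{equation}\label{Q}
\begin{gathered}
n\cdot Qn\;=\;\frac1{\rho_+-\rho_-}\int_{\rho_-}^{\rho_+}
\Big\{\kappa(r)-\frac{\Phi(r)}8\sum_{y\ne z}f_{yz}(r)\,b_{yz}(n)\Big\}\,dr\;,\\
b_{yz}(n)\;=\;(y\cdot n)^2+(z\cdot n)^2-4(y\cdot n)(z\cdot n)
+2\sum_{i=1}^dg_i(y-z)\,n_i^2\;.
\end{gathered}
\end{equation}
The sum runs over ordered pairs in $\Lambda$. Denote by $\la_{\min}$ and $\la_{\max}$ the
smallest and the largest eigenvalue of $Q$.

\subsection{Phase diagram}

The main result of the article reads as follows.

\begin{theorem}\label{main}
Assume {\rm (H1)} and {\rm (H2)}, and let $g$ be a cylinder function.
\begin{itemize}
\item[(a)] If $h+\la_{\min}<0$, then
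\[
\lim_{N\to\infty}\ \limsup_{t\to\infty}\
\big|\E_{\mathbf 0}[g(\eta_t)]-\nu_{\rho_-}(g)\big|\;=\;0\;.
\]
\item[(b)] If $h+\la_{\max}<0$, then
\[
\lim_{N\to\infty}\ \limsup_{t\to\infty}\ \sup_{\eta\in\Omega}\
\big|\E_{\eta}[g(\eta_t)]-\nu_{\rho_-}(g)\big|\;=\;0\;.
\]
\end{itemize}
Assertion {\rm (a)} holds with $\mathbf 1,\rho_+$ in place of $\mathbf 0,\rho_-$ if
$h+\la_{\max}>0$, and {\rm (b)} holds with $\rho_+$ in place of $\rho_-$ if
$h+\la_{\min}>0$. The limits in $N$ are uniform over compact sets of perturbations
$\hat c$ which satisfy the relevant strict inequality.
\end{theorem}

Limit points of the Ces\`aro averages of the laws of $\eta_t$ are invariant. Taking them
from $\mathbf 0$ and from $\mathbf 1$, we obtain the next result.

\begin{corollary}\label{cor}
If $-\la_{\max}<h<-\la_{\min}$, then for all large $N$ the process has two distinct
translation-invariant invariant measures $\mu_N^\pm$, and
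$\mu_N^\pm\to\nu_{\rho_\pm}$ weakly as $N\to\infty$. If $h<-\la_{\max}$, resp.\
$h>-\la_{\min}$, every sequence of invariant measures converges to $\nu_{\rho_-}$,
resp.\ $\nu_{\rho_+}$.
\end{corollary}

By the uniformity in $\hat c$, if $\la_{\min}<\la_{\max}$ then for each large $N$ the
non-ergodic rates contain an open ball, of radius of order $N^{-2}$, in the space of all
functions of the coordinates in $\Lambda$. The second theorem shows that this is the
typical case. Let $\sigma(x)=2\eta(x)-1$.

\begin{theorem}\label{generic}
{\rm (a)} Fix $\Lambda$, and functions $B$, $D$ for which {\rm (H2)} holds. Among the
strictly positive rates which satisfy {\rm (H1)} and have birth and death rates $B$ and
$D$, those with $\la_{\min}<\la_{\max}$ form an open dense set.

{\rm (b)} Let $1/2<\gamma<1$, $0<2|\theta|<d(1-\gamma)^2$, and
\begin{align*}
c(\eta)\;=\;&\sum_{i=1}^d\big[1-\gamma\sigma(0)\sigma(e_i)\big]
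\big[1-\gamma\sigma(0)\sigma(-e_i)\big]\\
&+\;\theta\,\sigma(0)\big[\sigma(e_1)\sigma(-e_1)-\sigma(e_2)\sigma(-e_2)\big]\;.
\end{align*}
Then {\rm (H1)} and {\rm (H2)} hold and $\la_{\min}<0<\la_{\max}$. In particular, with
$\hat c=0$, the process is not ergodic for any large $N$.
\end{theorem}

\begin{remark}
For $\theta=0$ the rate in {\rm (b)} is the Ising-type rate of \cite{dfl}, summed over the
coordinate directions. The functions $B$ and $D$ do not depend on $\theta$. They
determine the hydrodynamic equation and the dynamical rate function of \cite{lt}, but
they do not determine the phase diagram.
\end{remark}

\begin{remark}\label{limits}
If $c$ is invariant under all symmetries of the lattice, $Q$ is a multiple of the
identity. If $c$ is invariant under the global spin flip, $Q=0$. In these cases Theorem
\ref{main} locates the change of phase up to $o(N^{-2})$, but does not decide whether
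there is coexistence. Moreover, {\rm (b)} states that all invariant measures are close to
one Bernoulli measure. We do not prove that there is only one.
\end{remark}

\section{Fluctuations of the density}

Let $\nabla_i\varphi(x)=N[\varphi(x+e_i)-\varphi(x)]$,
$\De_N\varphi(x)=N^2\sum_{y\sim x}[\varphi(y)-\varphi(x)]$ and $P_t=e^{t\De_N/2}$. We use
the standard bounds
\begin{equation}\label{heat}
P_t(x,y)\le C(1+N^2t)^{-d/2}\;,\qquad
|\nabla^kP_t\varphi|_\infty\le C(t+N^{-2})^{-k/2}|\varphi|_\infty\;,\quad k\le3\;.
\end{equation}

In this section and in the next one the initial configuration $\eta$ is deterministic and
arbitrary. Set
\[
\rho_t(x)=\E_\eta[\eta_t(x)]\;,\quad \xi_t=\eta_t-\rho_t\;,\quad
\om_A(t)=\prod_{x\in A}\xi_t(x)\;,\quad v_A(t)=\E_\eta[\om_A(t)]\;.
\]
Since $\partial_t\rho_t(x)=(1/2)\De_N\rho_t(x)+\E_\eta[f_N(\tau_x\eta_t)]$ and the last term
is bounded, Duhamel's formula gives, for $t,r\le2$ and $\de\le t$,
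\begin{equation}\label{duh}
\rho_t=P_\de\rho_{t-\de}+O(\de)\;,\qquad
|\nabla P_r\rho_t|_\infty\le C(t+r+N^{-2})^{-1/2}\;.
\end{equation}
It also gives $|\nabla^2\rho_t|_\infty\le C\log N$ for $t\in[t_0,2]$, for any fixed $t_0>0$.

\subsection{Graphical construction}

Each bond carries a Poisson clock of rate $N^2/2$, at whose rings its spins are exchanged.
Each site carries a clock of rate $\bar c=4\max c$, whose rings come with independent
uniform variables $u$. At a ring at $x$ the spin becomes $1$ if
$u\le\mathfrak p(\tau_x\eta)$ and $0$ otherwise, where $\mathfrak p=c_N/\bar c$ on
$\{\eta(0)=0\}$ and $\mathfrak p=1-c_N/\bar c$ on $\{\eta(0)=1\}$. Note that
$\mathfrak p\le1-\mathfrak p_0$ for some $\mathfrak p_0>0$. We refer to all these data as
\emph{marks}, and $\F_t$ is generated by the marks up to time $t$.

The \emph{set of influence} of $(x,t)$ starts as $\{x\}$ and evolves backwards in time. Its
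elements follow the exchanges, and $y+\Lambda$ is added when the clock of an element $y$
rings. The event that it stays in a cube down to time $0$ depends only on the marks which
touch the cube. On this event, $\eta_t(x)$ is a function of those marks and of the initial
configuration in the cube.

\begin{lemma}\label{local}
For $t\ge N^{-2}$, the set of influence of $(x,t)$ leaves $x+[-\ell,\ell]^d$ with
probability at most $C\exp\{Ct-\ell/(N\min\{1,\sqrt t\})\}$.
\end{lemma}

\begin{proof}
Let $\mathcal D_s$ be the set after a backward time $s$. For $|\vartheta|\le1$, the process
$e^{-C(N^2\vartheta^2+1)s}\sum_{y\in\mathcal D_s}e^{\vartheta(y_i-x_i)}$ is a
supermartingale. Indeed, each element performs a random walk, and a ring multiplies its
contribution by at most a constant. Apply the maximal inequality with
$\vartheta=\pm1/(N\min\{1,\sqrt t\})$.
\end{proof}

Call a family of centered variables $Y_x$ \emph{$\ell$-local} if, for every $p$, $Y_x$ is
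within $O(N^{-4})$ in $L^p$ of its conditional expectation given the marks in
$x+[-\ell,\ell]^d$. Let $\varphi^*_\ell$ be the largest mass of $|\varphi|$ on a cube of
side $\ell$. For such a family and $p\ge2$,
\begin{equation}\label{decor}
\Big\|\sum_x\varphi(x)Y_x\Big\|_p\le
C\big(|\varphi|_1\,\varphi_\ell^*\big)^{1/2}\sup_x\|Y_x\|_p+CN^{-4}|\varphi|_1\;.
\end{equation}
To see this, replace $Y_x$ by the conditional expectation and group the sites in cubes of
side $\ell$. The sums over the cubes split into a bounded number of independent families, to
which Burkholder's inequality applies.

\subsection{Stirring}

Denote by $X_t^x$ the position of the particle which starts at $x$ and follows the exchanges.
For a finite set $A$, let $\mathcal S_t\xi(A)=E\big[\prod_{x\in A}\xi(X_t^x)\big]$, where only
the exchanges are averaged.

\begin{lemma}\label{stir}
For $x\ne y$ and fixed $R$,
\begin{equation}\label{close}
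P\big[\,|X^x_t-X^y_t|\le R\,\big]\le C(1+N^2t)^{-d/2}\;.
\end{equation}
If $\xi$ is a random function with $|\xi|\le1$, $|A|$ is bounded and $N^{-2}\le t\le1$, then
\begin{equation}\label{fact}
\Big\|\mathcal S_t\xi(A)-\prod_{x\in A}P_t\xi(x)\Big\|_p\le
\frac{C\log N}{(N^2t)^{d/2}}+\frac C{N^2}\sup_{x,i}\|\nabla_iP_{t/2}\xi(x)\|_{2p}^2\;.
\end{equation}
\end{lemma}

\begin{proof}
We compare stirring with independent walks, as in \cite[Chapter VIII]{lig}. On a product
function, the two generators differ only through pairs of adjacent particles. Let
$A_t=\{X^x_t:x\in A\}$. Differentiating $\mathcal S_{t-s}(P_s\xi)(A)$ in $s$ gives
\begin{align*}
&\prod_{x\in A}P_t\xi(x)-\mathcal S_t\xi(A)\\
&\quad=\frac{N^2}2\int_0^tE\Big[\sum_{\{y,z\}\subset A_{t-s},\ y\sim z}
\big(P_s\xi(y)-P_s\xi(z)\big)^2\prod_{w\in A_{t-s}\setminus\{y,z\}}P_s\xi(w)\Big]ds\;.
\end{align*}
For $A=\{x,y\}$ the right-hand side is nonnegative. Choosing $\xi=\mathbf 1_{\{a,b\}}$, we get
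$P[A_t=\{a,b\}]\le P_t\xi(x)P_t\xi(y)$. Summing over $|a-b|\le R$ and using \eqref{heat} proves
\eqref{close}.

By \eqref{close} and Minkowski's inequality, the left-hand side of \eqref{fact} is at most
\[
C\int_0^t\big(1+N^2(t-s)\big)^{-d/2}\sup_{x,i}\|\nabla_iP_s\xi(x)\|_{2p}^2\,ds\;.
\]
For $s\le t/2$ use \eqref{heat}. For $s\ge t/2$ use $\nabla P_s=P_{s-t/2}\nabla P_{t/2}$ and
$d\ge3$.
\end{proof}

\subsection{Concentration}

Fix exponents $7/6<\beta<\alpha<6/5$. What matters in the next result is that $\alpha>1$.

\begin{proposition}\label{conc}
Let $\de=N^{-6/5}$. For every $p\ge2$, $t\le2$ and $\de/4\le r\le1$,
\[
\|P_r\xi_t(x)\|_p\le C(N^2r)^{-3/4}+CN^{-\alpha}\;,\qquad
\big\|\E_\eta[\xi_2(x)\,|\,\F_1]\big\|_p\le CN^{-\alpha}\;.
\]
\end{proposition}

\begin{proof}
We have $f(\tau_z\eta_s)=\sum_{A\subset\Lambda}\partial_Af(\tau_z\rho_s)\,\om_{z+A}(s)$. Let
$V_s\varphi(z)=\sum_{y\in\Lambda}\partial_yf(\tau_z\rho_s)\varphi(z+y)$, and let $\psi_s$ solve
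\[
-\partial_s\psi_s=(1/2)\De_N\psi_s+V_s^*\psi_s\;,\qquad\psi_t=P_r(x,\cdot)\;.
\]
By Dynkin's formula, $P_r\xi_t(x)=\mathcal M_t+\mathcal R$. Here
$\mathcal M_{t'}=\int_0^{t'}\sum_z\psi_s(z)\,dM_s(z)$, $M(z)$ is the martingale part of
$\eta(z)$, and
\[
\mathcal R=\sum_{A\subset\Lambda,\,|A|\ge2}\int_0^t\sum_z\psi_s(z)\,\partial_Af(\tau_z\rho_s)
\big[\om_{z+A}(s)-v_{z+A}(s)\big]\,ds+O(N^{-2})\;.
\]

The kernel of $V_s^*$ is dominated by a translation-invariant kernel of finite range, which
commutes with $P$. The perturbation series therefore gives
\[
|\psi_s|_1\le C\;,\qquad|\psi_s|_\infty\le b_s:=C\big(1+N^2(r+t-s)\big)^{-d/2}\;.
\]
The predictable bracket of $\mathcal M_{t'}$ is at most
$C\int_0^{t'}(|\nabla\psi_s|_2^2+|\psi_s|_2^2)\,ds$, which is at most $Cb_{t'}$ by the energy
identity for $\psi$. Its jumps are at most $2b_{t'}$. By the Burkholder--Rosenthal inequality,
\begin{equation}\label{mart}
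\|\mathcal M_{t'}\|_p\le Cb_{t'}^{1/2}\;.
\end{equation}

We turn to $\mathcal R$, to which the times $s\le\de$ contribute $O(\de)$. For $s\ge\de$, let
$\bar\om_A(s)=\E_\eta[\om_A(s)\,|\,\F_{s-\de}]$, and let $W_s$ be the integrand of $\mathcal R$
with $\bar\om$ in place of $v$. Fix a small $a>0$. Given $\F_{s-\de}$, the variables
$\om_{z+A}(s)-\bar\om_{z+A}(s)$ are $\ell$-local with $\ell=N^{1+a}\sqrt\de$, by Lemma
\ref{local}. By \eqref{decor},
\[
\|W_s\|_p\le CN^{ad/2}\big(1+(t-s)/\de\big)^{-d/4}\;.
\]
For fixed $s$, the $W_{s+j\de}$, $j\ge1$, are martingale differences. As $\sum_jj^{-d/2}<\infty$,
Burkholder's inequality gives $\|\int_\de^tW_s\,ds\|_p\le C\de N^{ad/2}\le CN^{-\alpha}$.

It remains to bound $\bar\om_A(s)$, $|A|\ge2$, and its mean $v_A(s)$. With probability
$1-O(\de)$, no site clock rings on the backward stirring paths issued from $A$ during
$[s-\de,s]$. Expand $\om_A(s)$ in monomials of $\eta_s$, and apply \eqref{fact} to $\eta_{s-\de}$.
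This shows that $\bar\om_A(s)$ differs in $L^p$ from
$\prod_{y\in A}[P_\de\eta_{s-\de}(y)-\rho_s(y)]$ by at most
\[
CN^{-6/5}\log N+CN^{-2}\sup_{y,i}\|\nabla_iP_{\de/2}\eta_{s-\de}(y)\|_{2p}^2\;.
\]
Let $m_p(s)=\sup_y\|P_{\de/4}\xi_s(y)\|_p$. By \eqref{duh}, each factor of the product equals
$P_\de\xi_{s-\de}(y)+O(\de)$. By \eqref{heat} and \eqref{duh}, the last supremum is at most
$C/s+C\de^{-1}m_{2p}(s-\de)^2$. Hence
\[
\|\bar\om_A(s)\|_p\le C\big\{m_{2p}(s-\de)^2+N^{-6/5}\log N+N^{-2}/s\big\}\;,
\]
and consequently
\begin{equation}\label{rem}
\|\mathcal R\|_p\le CN^{-\alpha}+C\int_0^tm_{2p}(s)^2\,ds\;.
\end{equation}

Since $|\xi|\le1$, we have $m_{2p}^2\le m_p$. Taking $r=\de/4$ in \eqref{mart} and \eqref{rem},
Gronwall's lemma yields $m_p\le CN^{-3/5}$ for every $p$. Inserting this in \eqref{rem} gives
$\|\mathcal R\|_p\le CN^{-\alpha}$, and the first assertion follows.

For the second one, note that $\E_\eta[\xi_2(x)\,|\,\F_{2-\de}]=P_\de\xi_{2-\de}(x)+O(\de)$. With
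$t=2-\de$ and $r=\de$,
\[
\E_\eta[\xi_2(x)\,|\,\F_1]=\mathcal M_1+\E_\eta[\mathcal R\,|\,\F_1]+O(\de)\;,
\]
and $\|\mathcal M_1\|_p\le CN^{-d/2}$ by \eqref{mart}.
\end{proof}

\section{The hydrodynamic equation to second order}

For $r\in[0,1]$, $w\in\R^d$ and a symmetric matrix $H$, let
\begin{align*}
\Gamma(r,w,H)\;=\;&\hat F(r)+\kappa(r)+\frac12\sum_yf_y(r)\,y\cdot Hy\\
&+\frac12\sum_{y\ne z}f_{yz}(r)\Big\{(y\cdot w)(z\cdot w)-\frac12\sum_ig_i(y-z)w_i^2\Big\}\;.
\end{align*}
We write $\nabla^2\varphi$ for the matrix $(\nabla_i\nabla_j\varphi)$.

\begin{proposition}\label{eq2}
Fix $t_0\in(0,1)$. Uniformly in $\eta$, $x$ and $t\in[t_0,2]$,
\begin{equation}\label{eff}
\partial_t\rho=\frac12\De_N\rho+F(\rho)+\frac1{N^2}\,\Gamma(\rho,\nabla\rho,\nabla^2\rho)
+o(N^{-2})\;.
\end{equation}
Moreover, $|\nabla\rho_t|_\infty+|\nabla^2\rho_t|_\infty\le C$,
$|\nabla^3\rho_t|_\infty\le C\log N$, and for every cylinder function $g$,
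\begin{equation}\label{le}
\E_\eta[g(\tau_x\eta_t)]=\nu_{\rho_t(x)}(g)+O(1/N)\;.
\end{equation}
\end{proposition}

The proof rests on the following estimate of the correlations.

\begin{lemma}\label{corr}
Fix $t_0>0$ and $k\ge2$. For $t\in[t_0,2]$ and $2\le|A|\le k$, we have $|v_A(t)|\le CN^{-2}$. For a
fixed set $A$ with $|A|\ge2$,
\[
N^2v_{x+A}(t)=\sum_{A'}G(A,A')\,s_{A'}(\rho_t(x))
-\frac12\,\mathbf 1_{A=\{y,z\}}\sum_ig_i(y-z)\,[\nabla_i\rho_t(x)]^2+o(1)\;,
\]
where the second term is present only if $A$ is a pair $\{y,z\}$.
\end{lemma}

\begin{proof}
All times below exceed $t_0/4$, so that $|\nabla\rho|\le C$. Let $\LL_K$ act on functions of finite
sets, and put $d_{xy}=\rho(y)-\rho(x)$. Computing $\LL_N\om_A$ and using the equation for $\rho$, we
find
\begin{align*}
\partial_tv_A\;=\;&\frac{N^2}2(\LL_Kv)(A)+\frac{N^2}2\sum_{\{x,y\}\subset A,\ x\sim y}
\Big\{2d_{xy}\,(v_{A\setminus y}-v_{A\setminus x})-d_{xy}^2\,v_{A\setminus\{x,y\}}\Big\}\\
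&+\sum_{x\in A}\E_\eta\Big[\big(f_N(\tau_x\eta_t)-\E_\eta[f_N(\tau_x\eta_t)]\big)\,
\om_{A\setminus x}\Big]\;.
\end{align*}
Here $v_\varnothing=1$ and $v_{\{x\}}=0$. Let $b_k(t)=\sup_{2\le|A|\le k}|v_A(t)|$ and
$k'=k+|\Lambda|$. In the last line, expand $f$ in the variables $\xi$ and reduce squares by
$\xi^2=\rho(1-\rho)+(1-2\rho)\xi$. The constant term is $s_A[\rho_t]$, defined as $s_A(r)$ with the
profile $\rho_t$ in place of the constant $r$. The other terms are $O(b_{k'}+N^{-2})$. Thus
\begin{gather*}
\partial_tv_A=\frac{N^2}2(\LL_Kv)(A)+\Sigma_A+\mathcal E_A\;,\qquad
\Sigma_A=s_A[\rho_t]-\frac12\sum_{x,i}\mathbf 1_{A=\{x,x+e_i\}}[\nabla_i\rho_t(x)]^2\;,\\
|\mathcal E_A|\le C\,(b_{k'}+N^{-2})\,\big(1+N\,\mathbf 1\{A\text{ contains a bond}\}\big)\;.
\end{gather*}

Let $\de=N^{-1/2}$, and let $A_r$ be the set $A$ transported by the stirring. Then
\[
v_A(t)=\E_\eta\big[\mathcal S_\de\xi_{t-\de}(A)\big]
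+\int_0^\de E\big[\Sigma_{A_r}(t-r)+\mathcal E_{A_r}(t-r)\big]\,dr\;.
\]
By Proposition \ref{conc}, $\|P_{\de/4}\xi_{t-\de}(x)\|_2\le CN^{-9/8}$. By \eqref{fact} and
\eqref{heat}, the first term is therefore $O(N^{-9/4}\log N)$. The function $\Sigma_A$ is bounded and
vanishes unless $A$ has bounded diameter. By \eqref{close}, its contribution is $O(N^{-2})$. Again by
\eqref{close}, the contribution of $\mathcal E$ is at most
$C(\de+N^{-1})\sup_{[t-\de,t]}(b_{k'}+N^{-2})$. Hence
\[
b_k(t)\le CN^{-2}+CN^{-1/2}\sup_{s\in[t-\de,t]}b_{k'}(s)\;.
\]
Four iterations, starting from $b\le1$, prove the first assertion, for all $k$ and $t_0$.

It follows that $\mathcal E$ contributes $O(N^{-5/2})$, so that
\[
N^2v_{x+A}(t)=\int_0^{N^2\de}E\big[\Sigma_{x+\bar A_u}(t-uN^{-2})\big]\,du+o(1)\;,
\]
where $\bar A_u$ is the exclusion process generated by $\LL_K/2$. The integrand is at most
$C(1+u)^{-d/2}$. Since $\nabla^2\rho$ and $\partial_t\rho$ are $O(\log N)$, for bounded $u$ and bounded
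$|y-x|$ the values of $\rho$ and $\nabla\rho$ at $(t-uN^{-2},y)$ and at $(t,x)$ differ by $o(1)$.
Dominated convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eq2}]
Expanding $g$ in the variables $\xi$, we get \eqref{le} from Lemma \ref{corr} and \eqref{duh}. In the same
way,
\begin{equation}\label{src}
\E_\eta[f_N(\tau_x\eta_t)]=f(\tau_x\rho_t)+\sum_{A\subset\Lambda,\,|A|\ge2}f_A(\rho_t(x))\,v_{x+A}(t)
+\frac{\hat F(\rho_t(x))}{N^2}+O(N^{-3})\;.
\end{equation}
In particular, the left-hand side has a bounded discrete gradient for $t\ge t_0/2$. Duhamel's formula from
time $t_0/2$ and \eqref{heat} give the bounds on $\nabla^2\rho$ and $\nabla^3\rho$.

By (H1), $f_y=f_{-y}$. Taylor's formula for $f$ at the constant configuration $\rho(x)$ thus yields
\[
N^2\big[f(\tau_x\rho)-F(\rho(x))\big]=\frac12\sum_yf_y\;y\cdot\nabla^2\rho\,y
+\frac12\sum_{y\ne z}f_{yz}\,(y\cdot\nabla\rho)(z\cdot\nabla\rho)+o(1)\;.
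\]
Inserting this and Lemma \ref{corr} in \eqref{src} proves \eqref{eff}.
\end{proof}

\section{Propagation of fronts}

Let $X(\eta)(x)=\E_\eta[\eta_1(x)]$, and define
\[
R_t(x)=\E\big[\eta_{t+1}(x)\,\big|\,\F_{\lfloor t\rfloor}\big]\;,\qquad t\ge0\;.
\]
At integer times $R_k=X(\eta_k)$. By the Markov property, on each interval $[k,k+1)$ the function $R$
satisfies \eqref{eff} and the derivative bounds of Proposition \ref{eq2}. The jumps $J_k=R_k-R_{k-}$ are
martingale differences. Given $\F_{k-1}$, they satisfy $\|J_k(x)\|_p\le CN^{-\alpha}$ by Proposition
\ref{conc}, and they are $N^{1+a}$-local for every $a>0$ by Lemma \ref{local}.

We follow $R$ during a time $T$ and with a tolerance $q$, where
\[
T=\lceil N^{7/8}\rceil\;,\qquad q=N^{-7/6}\;.
\]
These are chosen so that $N^{-\beta}\ll q\ll TN^{-2}$ and $(TN^{-2})^2\ll N^{-2}$.

The comparison arguments are localized by the function
\[
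\Pi(t,x)=e^{C_1t-C_2T}\sum_{i=1}^d2\cosh(x_i/N)\;,\qquad C_2=2C_1+1\;,
\]
where $C_1$ is so large that
\begin{equation}\label{pen}
\partial_t\Pi-(1/2)\De_N\Pi\;\ge\;\big(1+\max_{[0,1]}|F'|\big)\,\Pi\;.
\end{equation}
Let $\BB=[-C_2TN,C_2TN]^d\cap\Z^d$. Then $\Pi\ge1$ outside $\BB$, and $\Pi(t,0)\le2de^{-T}$ for $t\le2T$.
By Markov's inequality, for every $p$, with probability at least $1-N^{-p}$,
\begin{equation}\label{jumps}
|J_k(x)|\le N^{-\beta}\quad\text{for all }k\le2T,\ |x|_\infty\le2C_2TN\;.
\end{equation}
We first treat the bulk phases.

\begin{lemma}\label{bulk}
Fix $p$. For every initial configuration $\eta$, with probability at least $1-N^{-p}$,
\[
\rho_--q/2\le R_t(0)\le\rho_++q/2\qquad\text{for all }t\in[T,2T]\;.
\]
If $X(\eta)\le\rho_-+3q$ on $\BB$, the upper bound can be replaced by $\rho_-+q/2$.
\end{lemma}

\begin{proof}
Work on the event \eqref{jumps}. Let $y_t$ solve $y'=F(y)+C_3N^{-2}$ between integer times, and jump by
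$N^{-\beta}$ at integer times. Take $y_0=1$ in the first case and $y_0=\rho_-+3q$ in the second. By (H2),
$y_t\in(0,1]$, and for $t\ge T$ it is at most $\rho_++CN^{-\beta}$ and $\rho_-+CN^{-\beta}$, respectively.

The function $w=y+\Pi-R$ is positive at time $0$ and outside $\BB$, and its jumps in $\BB$ are nonnegative.
Suppose that $w$, or its left limit, vanishes for the first time at $(t,x)$. By \eqref{eff} and \eqref{pen},
at this point
\[
0\ge\partial_tw\ge(1/2)\De_Nw+\Pi+(C_3-C)N^{-2}\;.
\]
As $\De_Nw\ge0$ there, this is impossible if $C_3$ is large. Hence $R_t(0)\le y_t+\Pi(t,0)$. The lower bound is
proved in the same way.
\end{proof}

Let $U$ be the increasing standing wave which joins $\rho_-$ to $\rho_+$, so that $U''/2+F(U)=0$ and
$(U')^2=\Phi(U)$; see Section 8. For a unit vector $n$, set
\[
\vv(n)=\frac{(\rho_+-\rho_-)\,(h+n\cdot Qn)}{\int_\R(U')^2}\;.
\]
The main result of the section bounds the speed of a front with normal $n$ by $N^{-2}\vv(n)$. It assumes only an
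upper bound on the initial density.

\begin{proposition}\label{front}
Fix $p$ and $\e>0$. The following holds for large $N$, for all unit vectors $n$ and all $a_0\in\R$. Write
$\zeta(x)=n\cdot x/N-a_0$. If $X(\eta)\le U(\zeta)+3q/2$ on $\BB$, then with probability at least $1-N^{-p}$,
\[
X(\eta_T)(0)\;\le\;U\big(\zeta(0)+[\vv(n)+2\e]\,TN^{-2}\big)+q/2\;.
\]
\end{proposition}

We begin with the linear response to the jumps. Let $K_t$ be the semigroup generated by
$(1/2)\De_N+F'(U(\zeta))$. Its kernel is symmetric and nonnegative. Let $\chi$ be a cutoff function which equals $1$
on $\BB$, vanishes for $|x|_\infty>2C_2TN$, and has bounded discrete derivatives up to order three. Define
\[
z_t=\sum_{1\le k\le t}K_{t-k}(\chi J_k)\;.
\]
We will use twice the discrete Taylor formula. If $|\nabla^3\varphi|_\infty\le C\log N$, $j=\lfloor N^{2/3}\rfloor$
and $y\in\{-1,0,1\}^d$, then
\begin{equation}\label{taylor}
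y\cdot\nabla^2\varphi(x)\,y=(N/j)^2\big[\varphi(x+jy)+\varphi(x-jy)-2\varphi(x)\big]+O(N^{-1/3}\log N)\;.
\end{equation}

\begin{lemma}\label{resp}
For every $p$, with probability at least $1-N^{-p}$, we have $|z_t|_\infty\le CN^{-\beta}$ and
$|\nabla^2z_t|_\infty=o(1)$ for all $t\le T$.
\end{lemma}

\begin{proof}
Let $\tilde Z(t,u)$, $u\in\R^d$, be a bounded supersolution of
$\partial_t-(1/2)\De-F'(U(n\cdot u-a_0))$ with bounded spatial derivatives up to order four. Restrict it to
$u=x/N$. Replacing $\De$ by $\De_N$ produces an error $O(N^{-2})$, and therefore
\begin{equation}\label{ker}
K_t\tilde Z(0,\cdot)\le\tilde Z(t,\cdot)+CN^{-2}\int_0^t|K_s1|_\infty\,ds\;.
\end{equation}
First take for $\tilde Z$ the function $Z(t,n\cdot u-a_0)$ of Lemma \ref{wave}. Since $TN^{-2}\to0$, we get
$|K_t1|_\infty\le C$ for $t\le T$.

Next fix a small $a>0$ and a cube of side $N^{1+a}$. As $d\ge3$, there is a two-dimensional plane orthogonal to $n$.
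Let $\bar u$ be the projection of $u$ on this plane, and $\bar u_0$ the one of the rescaled center of the cube. Take
\[
\tilde Z(t,u)=Z(t,n\cdot u-a_0)\;\frac{CN^{2a}}{N^{2a}+t}\,
\exp\Big\{-\frac{|\bar u-\bar u_0|^2}{2(N^{2a}+t)}\Big\}\;.
\]
This is a supersolution, and it is initially larger than $1$ on the cube. Since $T(1+T)\le N^2$, \eqref{ker} shows that
$K_t(x,\cdot)$ gives the cube a mass at most $CN^{2a}/(1+t)$.

By \eqref{decor}, $\|K_{t-k}(\chi J_k)(x)\|_p\le CN^{a-\alpha}(1+t-k)^{-1/2}$. By Burkholder's inequality,
\[
\|z_t(x)\|_p\le CN^{a-\alpha}\sqrt{\log N}\qquad\text{for every }p\;.
\]
Moreover, $\sum_x\|z_t(x)\|_2\le CT(TN)^d$, because $K$ is symmetric. By Schwarz inequality,
\[
\sum_x\E|z_t(x)|^p\le CT(TN)^d\,\big(N^{a-\alpha}\sqrt{\log N}\big)^{p-1}\;.
\]
Choose $a<\alpha-\beta$. Markov's inequality, with $p$ large, gives $|z_k|_\infty\le N^{-\beta}$ for all integers
$k\le T$ with the required probability. Between integers, $z_t=K_{t-k}z_k$.

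To bound the second derivatives, assume also \eqref{jumps}. By \eqref{taylor}, $|\nabla^2(\chi J_k)|_\infty=o(1)$. By
Duhamel's formula and \eqref{heat}, $|\nabla^2(K_s-P_s)\varphi|_\infty\le C\log N\,|\varphi|_\infty$ for $s\le1$. Apply this
first to $z_k=K_1z_{k-1}+\chi J_k$, and then to $z_t=K_{t-k}z_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{front}]
We construct a supersolution of \eqref{eff} which has the same jumps as $R$. Let
\[
\Gamma_n=\Gamma(U,U'n,U''n\otimes n)\;,\qquad G_n=\Gamma_n+\frac1{24}\sum_in_i^4\,U''''\;.
\]
We have $\int U''''U'=0$. Since $U''=\Phi'(U)/2$ and $f_y'=\sum_{z\ne y}f_{yz}$, an integration by parts gives
\[
\int_\R f_y(U)\,U''U'=-\frac12\sum_{z\ne y}\int_{\rho_-}^{\rho_+}f_{yz}(r)\,\Phi(r)\,dr\;.
\]
Changing variables to $r=U$ in the other terms and comparing with \eqref{Q}, we obtain
\[
\int_\R G_nU'=(\rho_+-\rho_-)(h+n\cdot Qn)=\vv(n)\int_\R(U')^2\;.
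\]
Put $\e'=\e\int(U')^2/(\rho_+-\rho_-)$. The function $(\vv(n)+\e)U'-G_n-\e'$ is then orthogonal to $U'$. By Lemma
\ref{wave}, it equals $\mathcal A\Theta$, where $\mathcal A=(1/2)\partial_\zeta^2+F'(U)$ and $\Theta$ is bounded together
with its derivatives. With $Z$ as in that lemma, define
\[
Y(t,\zeta)=N^{-2}\big[(\vv(n)+\e)\,t\,U'(\zeta)+\Theta(\zeta)\big]+2q\,Z(t,\zeta)\;,\qquad
\bar R=U(\zeta)+Y+z\;.
\]
Then $(\partial_t-\mathcal A)Y\ge N^{-2}(G_n+\e')$. For $t\le T$, the function $Y$ and its derivatives in $\zeta$ are
$O(N^{-9/8})$.

Work on the event of Lemma \ref{resp}, where $(Y+z)^2=o(N^{-2})$. We have
\[
(1/2)\De_NU(\zeta)+F(U(\zeta))=\frac1{24N^2}\sum_in_i^4\,U''''(\zeta)+O(N^{-4})\;.
\]
Hence, between integer times,
\begin{equation}\label{super}
\partial_t\bar R\ge(1/2)\De_N\bar R+F(\bar R)+N^{-2}\big(\Gamma_n+\e'-o(1)\big)\;.
\end{equation}

We claim that $w=\bar R+\Pi-R$ remains positive up to time $T$. It is positive at time $0$, since $Y(0,\cdot)>3q/2$, and it
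is always positive outside $\BB$. In $\BB$ it is continuous in time, because the jumps cancel. Suppose that it vanishes
for the first time at $(t,x)$. If $t$ is an integer, all functions below are left limits. By \eqref{eff}, \eqref{pen} and
\eqref{super}, at $(t,x)$,
\begin{equation}\label{touch}
0\ge(1/2)\De_Nw+\Pi+N^{-2}\big(\Gamma_n-\Gamma(R,\nabla R,\nabla^2R)+\e'-o(1)\big)\;.
\end{equation}
Since $\De_Nw\ge0$ there and the $\Gamma$'s are bounded, both $\Pi(t,x)$ and $\De_Nw(t,x)$ are $O(N^{-2})$.

Consider $\varphi=R_t-U(\zeta)=Y+z+\Pi-w$. As $w\ge0$ and $w(t,x)=0$,
\[
\varphi\le CN^{-9/8}\ \text{ within distance $N$ of }x\;,\qquad\varphi(x)\ge-CN^{-9/8}\;.
\]
Thus $N[\varphi(x\pm e_i)-\varphi(x)]\le CN^{-1/8}$. The sum of these two differences is $O(1/N)$, so that
$\nabla\varphi(x)=o(1)$. By \eqref{taylor}, $y\cdot\nabla^2\varphi(x)y\le o(1)$ for $y=e_i$ and $y=e_i\pm e_j$. On the other
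hand, by Lemma \ref{resp}, the trace of $\nabla^2\varphi(x)$ is $\De_N\varphi(x)+o(1)=o(1)$. The diagonal entries are therefore
$o(1)$, and then so are the others. It follows that $\Gamma(R,\nabla R,\nabla^2R)=\Gamma_n+o(1)$ at $(t,x)$. This contradicts
\eqref{touch} and proves the claim.

Finally, $Z(T,\cdot)\le CU'+o(1)$, and $N^{-\beta}\ll q\ll TN^{-2}$. At the origin, therefore,
\[
R_T\le U+[\vv(n)+2\e]\,TN^{-2}\,U'+o(q)\;.
\]
Since $(TN^{-2})^2=o(q)$, Taylor's formula completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

The global spin flip exchanges the two phases and changes the signs of $h$ and $Q$; see Section 7. It is thus enough to
prove (a) and (b) as stated. Let $\mathsf E$ be the line spanned by an eigenvector of $\la_{\min}$ in case (a), and
$\mathsf E=\R^d$ in case (b). There is $\e>0$ such that $\vv(n)\le-4\e$ for all unit vectors $n\in\mathsf E$. Put
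$\mathfrak a=\e TN^{-2}$. Below, $\hat c$ enters only through $\e$ and a bound on $|\hat c|$, which gives the asserted
uniformity.

\subsection{Local tests}

Let $\bar X(\eta)(x)$ be the value at $x$ of $X(\eta')$, where $\eta'$ equals $\eta$ on $x+[-TN,TN]^d$ and vanishes
elsewhere. By Lemma \ref{local}, $|\bar X-X|\le q/4$. Write $\bar X_s=\bar X(\eta_s)$, and call a set \emph{good} at time $s$
if $\bar X_s\le\rho_-+2q$ on it.

Every set is good for the configuration $\mathbf 0$. Indeed, in this case $\rho_t$ is constant in space, and
$\rho_{t_0}\le\rho_-/2$ for a small $t_0$. By \eqref{eff}, $X(\mathbf 0)=\rho_1<\rho_-$.

A \emph{test} at the site $x$ and the integer time $s$ is one of the following statements. In the third one $n\in\mathsf E$
is a unit vector and $a_0\in\R$.
\begin{itemize}
\item[(T1)] $\bar X_{s+T}(x)\le\rho_++3q/4$.
\item[(T2)] If $x+\BB$ is good at time $s$, then $\bar X_{s+T}(x)\le\rho_-+q$.
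\item[(T3)] If $\bar X_s(x')\le U(n\cdot x'/N-a_0)+q$ for all $x'\in x+\BB$, then
$\bar X_{s+T}(x)\le U(n\cdot x/N-a_0-2\mathfrak a)+q$.
\end{itemize}

\begin{lemma}\label{tests}
Fix $p$. Consider $k$ tests whose times belong to $\{s_0,s_0+T,s_0+2T,\dots\}$, and such that tests with the same time are at
distance at least $N^2$. For $N$ large, independently of $k$, the conditional probability given $\F_{s_0}$ that all of them fail is
at most $N^{-pk}$.
\end{lemma}

\begin{proof}
Consider a test at $(x,s)$. By Lemma \ref{bulk} and Proposition \ref{front}, given $\F_s$, it fails with probability at most
$N^{-p-1}$. Add to the failure the event that the set of influence of some $(x',s+T)$, $|x'-x|_\infty\le TN$, leaves
$x+[-CTN,CTN]^d$ during $[s,s+T]$. By Lemma \ref{local}, if $C$ is large, the union has conditional probability at most $N^{-p}$.
It is determined by $\eta_s$ and by the marks which touch this cube during $(s,s+T]$. As $TN\ll N^2$, the enlarged events attached
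to the same time $s$ are independent given $\F_s$. Condition successively on the times.
\end{proof}

\subsection{Growth of a good region}

Let $L=N^3$, $m=\lceil10L/\mathfrak a\rceil$, $T_*=mT$, $\ell=\sqrt d\,C_2T$ and $H=m\ell$. Fix an orthonormal basis of
$\mathsf E^\perp$. For $y\in\R^d$, let $\dd_y(x)$ be the Euclidean norm of the projection of $x/N-y$ on $\mathsf E$. Let
$\dd'_y(x)$ be the maximum norm of its projection on $\mathsf E^\perp$, which is $0$ in case (b).

\begin{lemma}\label{growth}
For $y\in\R^d$ and an integer $s$, there is a deterministic family $\mathcal T(y,s)$ of at most $N^C$ tests, with sites in
$\{\dd_y\le20L,\ \dd_y'\le3H\}$ and times $s+lT$, $0\le l<m$, which has the following property. Suppose that
$\{\dd_y\le L,\ \dd'_y\le3H\}$ is good at time $s$ and that no test of the family fails. Then $\{\dd_y\le9L,\ \dd'_y\le H\}$ is
good at time $s+T_*$, and $\{\dd_y\le L/4,\ \dd'_y\le H\}$ is good at all times $s+lT$, $1\le l\le m$.
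\end{lemma}

\begin{proof}
We omit the index $y$. Let $a_l=L/2+(l-1)\mathfrak a$, so that $a_m\in[10L,11L]$. Since $U$ approaches $\rho_\pm$ exponentially fast,
it suffices to prove that, for $1\le l\le m$,
\begin{equation}\label{ind}
\bar X_{s+lT}\le U(\dd-a_l)+q\quad\text{on }\{\dd\le20L,\ \dd'\le3H-l\ell\}\;.
\end{equation}
Note that $\dd$ and $\dd'$ differ from their values at $x$ by at most $\ell$ on $x+\BB$, and that $\ell\ll L$. For $l=1$, use (T2)
where $\dd\le3L/4$ and (T1) elsewhere.

To pass from $l$ to $l+1$, use (T2) where $\dd\le L/4$ and (T1) where $\dd\ge19L$. At any other site $x$, let $n$ be the direction of
the projection of $x/N-y$ on $\mathsf E$. For $x'\in x+\BB$,
\[
\dd(x')\le n\cdot(x'/N-y)+C\ell^2/L\le n\cdot(x'/N-y)+\mathfrak a\;.
\]
By \eqref{ind}, the hypothesis of (T3) holds with $a_0=n\cdot y+a_l-\mathfrak a$. Its conclusion is \eqref{ind} for $l+1$ at $x$. The
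family $\mathcal T(y,s)$ consists of the tests just used.
\end{proof}

We will let $y$ range over a grid with spacing of order $L$ along $\mathsf E$ and of order $H$ along $\mathsf E^\perp$, and $s$ over
$s_0+kT_*$, $k\ge0$. Call $(y,s)$ \emph{faulty} if some test in $\mathcal T(y,s)$ fails. Among $k$ given grid points, one can choose at
least $k/C$ such that those with the same $s$ have their regions at mutual distance at least $N^2$. Sum over the choice of a failing
test for each of them, and apply Lemma \ref{tests} with $p$ large. We obtain, for any fixed $p'$ and all large $N$,
\begin{equation}\label{prod}
\PP\big[\,k\text{ given grid points are all faulty}\ \big|\ \F_{s_0}\big]\le N^{-p'k}\;,\qquad k\ge1\;.
\end{equation}

Both parts of the theorem reduce to the following assertion, for the relevant initial configurations and with $s_0=0$ or $1$:
\begin{equation}\label{goal}
\lim_{N\to\infty}\ \limsup_{l\to\infty}\ \sup_\eta\
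\PP_\eta\big[\,\BB\text{ is not good at time }s_0+lT\,\big]=0\;.
\end{equation}
Indeed, write a large $t$ as $s_0+lT+t'$ with $t'\in[T,2T]$. If $\BB$ is good at time $s_0+lT$, Lemma \ref{bulk} shows that
$|R_t(0)-\rho_-|\le q/2$ with probability at least $1-1/N$. By \eqref{le},
$\E_\eta[g(\eta_{t+1})]=\E_\eta[\nu_{R_t(0)}(g)]+O(1/N)$, and the theorem follows.

\subsection{Stability}

We use Toom's theorem \cite[Theorems 5 and 6]{toom}, see also \cite{gacs,pon}, in the following form.

\begin{theorem}[Toom]\label{toom}
Let $\phi:\{0,1\}^{\Z^d}\to\{0,1\}$ be a nondecreasing cylinder function. Assume that the cellular automaton defined by $\phi$ turns
every configuration with finitely many ones into $\mathbf 0$ in finite time. For every $\de>0$ there is $\de'>0$ with the following
property. Let $\varsigma_k\in\{0,1\}^{\Z^d}$, $k\ge0$, be random, with $\varsigma_0=\mathbf 0$, and suppose that for all finite sets $A$
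\[
P\big[\varsigma_{k+1}(z)\ne\phi(\tau_z\varsigma_k)\text{ for all }(z,k)\in A\big]\le(\de')^{|A|}\;.
\]
Then $P[\varsigma_k(z)=1]\le\de$ for all $z$ and $k$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} (a)]
Start from $\mathbf 0$, and take $s_0=0$. For $(i,j)\in\Z\times\Z^{d-1}$, let $y_{i,j}$ be the point with coordinates $2iL$ along
$\mathsf E$ and $2jH$ along $\mathsf E^\perp$. The \emph{cell} $(i,j)$ is the set $\{\dd\le L,\ \dd'\le H\}$ centered at $y_{i,j}$. The
set $\{\dd\le L,\ \dd'\le3H\}$ with the same center is the union of the cells $(i,j')$, $|j'-j|_\infty\le1$. We call it the \emph{row}
$(i,j)$.

Say that there is an error at $(i,j,k)$ if $(y_{i-1,j},kT_*)$ or $(y_{i+1,j},kT_*)$ is faulty. By Lemma \ref{growth}, if there is no
error and one of the two rows $(i\pm1,j)$ is good at time $kT_*$, then the cell $(i,j)$ is good at time $(k+1)T_*$. Define
\[
\phi(\varsigma)=\min\Big\{\max_{|j|_\infty\le1}\varsigma(1,j)\,,\ \max_{|j|_\infty\le1}\varsigma(-1,j)\Big\}\;.
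\]
This rule does not depend on $N$. At each step it shortens the range of the first coordinate of the ones, so that Theorem \ref{toom}
applies to it.

Let $\varsigma_0=\mathbf 0$. Let $\varsigma_{k+1}(z)=1$ if there is an error at $(z,k)$, and $\varsigma_{k+1}(z)=\phi(\tau_z\varsigma_k)$
otherwise. By induction, the cell $z$ is good at time $kT_*$ whenever $\varsigma_k(z)=0$. Errors at $k$ given points require at least
$k/2$ faulty grid points, which can be chosen in at most $2^k$ ways. By \eqref{prod}, their probability is at most $N^{-k}$. By Theorem
\ref{toom}, the row $(0,0)$ is good at time $kT_*$ with probability $1-o(1)$, uniformly in $k$. The last assertion of Lemma \ref{growth}
now gives \eqref{goal}.
\end{proof}

\subsection{Invasion}

\begin{proof}[Proof of Theorem \ref{main} (b)]
Take $s_0=1$, and let $y_j=jLe_1$, $j\in\Z$. We call $\{\dd_{y_j}\le L\}$ the \emph{ball} $j$.

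Consider the event that, during $[0,1]$, no exchange touches $\{\dd_{y_j}\le2L\}$, and that the clock of every site of this set rings, the
last time with $u>1-\mathfrak p_0$. On this event $\eta_1$ vanishes on the set, whatever $\eta_0$ is, and the ball $j$ is good at time $1$.
These events have a positive probability, which depends on $N$, and they are independent for $j\in5\Z$. Hence, with a probability which
tends to $1$ as $\bar k\to\infty$, uniformly in $\eta_0$, some ball $j_0$ with $|j_0|\le\bar k$ is good at time $1$. Condition on $\F_1$,
and fix such a $j_0$.

We join this ball to the origin by the argument of Lipschitz percolation \cite{lip}. Let $j_k=\lfloor j_0(1-k/\bar k)\rfloor$ for
$0\le k\le\bar k$. For $i\ge0$, say that $(i,k)$ is \emph{closed} if $(y_{j_k+i},1+kT_*)$ is faulty. Consider the paths in
$\{i\ge0,\ 0\le k\le\bar k\}$ which start at level $i=0$ and make two kinds of steps. A step up, $(i,k)\to(i+1,k)$, is allowed only if
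$(i,k)$ is closed. A step down, $(i,k)\to(i-1,k\pm1)$, is always allowed. Let $i_k$ be the highest level which can be reached in column $k$.

If a level $i\ge1$ is reached in column $k$, it is reached by a self-avoiding path with $u\ge i$ steps up and fewer than $2u$ steps in all.
At most $2\cdot9^u$ such paths end in a given column, and each requires $u$ distinct closed points. By \eqref{prod}, all the $i_k$ are almost
surely finite, and $i_0=i_{\bar k}=0$ with probability $1-O(1/N)$, uniformly in $\bar k$.

By maximality, $(i_k,k)$ is not closed and $|i_{k+1}-i_k|\le1$. The centers of the balls $j_k+i_k$ and $j_{k+1}+i_{k+1}$ are therefore at
distance at most $2L$. When $i_0=i_{\bar k}=0$, Lemma \ref{growth} shows by induction that the ball $j_k+i_k$ is good at time $1+kT_*$. In
particular, the ball $0$ is good at time $1+\bar kT_*$, and $(y_0,1+\bar kT_*)$ is not faulty. Thus $\BB$ is good at the times
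$1+\bar kT_*+lT$, $1\le l\le m$. Letting $\bar k\to\infty$ and then $N\to\infty$ proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{generic}}

We first record the effect of the spin flip. If $c(\eta)$ is replaced by $c(\mathbf 1-\eta)$, the functions $F(r)$, $\Phi(r)$, $f_A(r)$ and
$s_A(r)$ become
\[
-F(1-r)\;,\qquad\Phi(1-r)\;,\qquad-(-1)^{|A|}f_A(1-r)\;,\qquad(-1)^{|A|}s_A(1-r)\;.
\]
Hence $\kappa(r)$ becomes $-\kappa(1-r)$, and $Q$ becomes $-Q$. The field changes sign when $\hat c$ is transformed in the same way. It is also
clear from \eqref{Q} that $Q$ is covariant under the symmetries of the lattice.

\begin{lemma}\label{slope}
Let $c$ satisfy {\rm (H1)} and {\rm (H2)}, and set
\[
c_\theta=c+\theta\,\sigma(0)\big[\sigma(e_1)\sigma(-e_1)-\sigma(e_2)\sigma(-e_2)\big]\;.
\]
As long as it is positive, $c_\theta$ satisfies {\rm (H1)} and has the same $B$ and $D$ as $c$. Moreover, $Q_{11}-Q_{22}$ is an affine
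function of $\theta$ with positive slope.
\end{lemma}

\begin{proof}
The bracket does not depend on $\eta(0)$ and has mean zero under every $\nu_r$. Hence $B$, $D$ and $\Phi$ are unchanged. The perturbation adds
$-4\theta$ to $f_{e_1,-e_1}$ and $4\theta$ to $f_{e_2,-e_2}$, and it does not affect the other $f_{yz}$. The term $\kappa$ cancels in
$Q_{11}-Q_{22}$. By \eqref{Q}, the slope is
\[
\frac{4\,[\,3+g_1(2e_1)-g_2(2e_1)\,]}{\rho_+-\rho_-}\int_{\rho_-}^{\rho_+}\Phi(r)\,dr\;.
\]
It remains to see that $g_1(2e_1)\ge g_2(2e_1)$. The number $g_i(2e_1)$ is the mean time spent at $\pm e_i$ by the difference $w$ of two
stirring particles, started from $2e_1$. Until it hits $\{|w_1|=|w_2|\}$, $w$ stays in $\{|w_1|>|w_2|\}$ and does not visit $\pm e_2$. From
that time on, the mean times spent at $\pm e_1$ and at $\pm e_2$ are equal by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
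For fixed $B$ and $D$, the matrix $Q$ depends continuously on $c$, and so the condition $\la_{\min}<\la_{\max}$ is open. By Lemma \ref{slope},
it holds for $c_\theta$ for all but at most one value of $\theta$. This proves (a).

The rate in (b) is positive and satisfies (H1). Its reaction term is
\[
F(r)=d\big[(2\gamma-1)(2r-1)-\gamma^2(2r-1)^3\big]\;,
\]
which satisfies (H2). For $\theta=0$ the rate is invariant under the exchange of the first two axes, so that $Q_{11}=Q_{22}$. By Lemma
\ref{slope}, $Q_{11}\ne Q_{22}$ for $\theta\ne0$. For every $\theta$, the rate is invariant under this exchange composed with the spin flip,
so that $Q_{22}=-Q_{11}$. Hence $Q$ has eigenvalues of both signs, and Corollary \ref{cor} applies with $h=0$.
\end{proof}

\section{Appendix}

We gather here the properties of the standing wave used in Section 5. Let $U$ solve $U'=\sqrt{\Phi(U)}$, $U(0)=\rho_0$. By (H2), $\Phi$ has
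double zeros at $\rho_\pm$. Thus $U$ increases from $\rho_-$ to $\rho_+$ and solves $U''/2+F(U)=0$. As $\zeta\to\pm\infty$, both $U'$ and
$|U-\rho_\pm|$ are comparable to $\exp\{-\sqrt{-2F'(\rho_\pm)}\,|\zeta|\}$. All derivatives of $U$ are bounded and decay exponentially. The
operator $\mathcal A=(1/2)\partial_\zeta^2+F'(U)$ annihilates $U'$. The first part of the next lemma is the linear version of the supersolution
of \cite{fm}.

\begin{lemma}\label{wave}
{\rm (a)} There are $\mu,C_0>0$ such that $Z(t,\zeta)=e^{-\mu t}+C_0(1-e^{-\mu t})U'(\zeta)$ satisfies $Z(0,\cdot)=1$ and
$(\partial_t-\mathcal A)Z\ge0$.

{\rm (b)} Let $\varphi$ be smooth and bounded together with its derivatives, and assume that $\int\varphi U'=0$. Then $\mathcal A\Theta=\varphi$
has a solution which is bounded together with its derivatives. The bounds depend only on those for $\varphi$ and on $F$.
\end{lemma}

\begin{proof}
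We have $(\partial_t-\mathcal A)Z=e^{-\mu t}\,[\,C_0\mu U'-\mu-F'(U)\,]$. If $\mu<\min|F'(\rho_\pm)|$, then $-\mu-F'(U)$ is positive outside a
compact set, and it suffices to take $C_0$ large.

For (b), let
\[
\Theta(\zeta)=2U'(\zeta)\int_0^\zeta\frac1{U'(s)^2}\Big(\int_{-\infty}^s\varphi\,U'\Big)\,ds\;.
\]
Differentiation shows that $\mathcal A\Theta=\varphi$. By the orthogonality and the exponential behavior of $U'$, the inner integral is at most
$C|\varphi|_\infty U'(s)$ in absolute value, and $U'(\zeta)\int_0^\zeta ds/U'(s)$ is bounded. Hence $\Theta$ is bounded. The bounds on its
derivatives follow from $\Theta''=2[\varphi-F'(U)\Theta]$.
\end{proof}

\end{document}
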